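\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\CSn}{\mathbb{C}S_n}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\noninv}{noninv}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmq}[thm]{Remark}
\numberwithin{equation}{section}

\title{Eigenvalues and limit profile of the\\ symmetrized shuffling operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract:} We bound every eigenvalue of the $k$-random-to-random shuffles by an explicit product, and show that the bound is attained on almost all of the part of the spectrum that governs mixing. From this we obtain the limit law of the entries of an arbitrary product of these shuffles: it is the law of the partition function of the continuum directed random polymer. This proves cutoff and determines the limit profile for all $1\le k<n$. It also shows that the critical exponent in Pinsky's law of large numbers for increasing subsequences is $2/5$.

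\textbf{Résumé :} Nous majorons chaque valeur propre des mélanges qui déplacent $k$ cartes au hasard par un produit explicite, atteint sur presque toute la partie utile du spectre. Nous en déduisons, pour tout $k$, la convergence abrupte et le profil limite, qui s'exprime à l'aide du polymère dirigé continu.

\section{Context}

Take $k$ cards at random out of a deck of $n$, and slide them back in at random positions. For $k=1$, this is the \textit{random-to-random shuffle} of Persi Diaconis and Laurent Saloff-Coste \cite{DSC}. For general $k$, it is a multiple of the operator $\nu_k$ of Victor Reiner, Franco Saliola and Volkmar Welker \cite{RSW}, who proved that these operators commute. Anton Dieker and Saliola \cite{DS} found the eigenvalues of $\nu_1$. Nadia Lafrenière \cite{Laf} then gave a recursion on tableaux for the eigenvalues of every $\nu_k$, and proposed using it to bound mixing times.

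The algebraic side has since been developed further. The spectrum of $\nu_1$ was lifted to the Hecke algebra in \cite{ABCCL}. Sarah Brauner, Patricia Commins, Darij Grinberg and Saliola \cite{BCGS} did the same for all $k$. They also solved Lafrenière's recursion in terms of symmetric functions, gave product formulas for hooks, and identified the second largest eigenvalue.

Much less is known about mixing. For $k=1$, the upper bound of Megan Bernstein and Evita Nestoridi \cite{BN} and the lower bound of Eliran Subag \cite{Subag} give cutoff at time $\frac34n\log n-\frac14n\log\log n$, with a window of order $n$. Nestoridi \cite{Nes} asked for the \textit{limit profile}, that is, the limit of the total variation distance inside this window. Samira Arfaee and Bryan Wong \cite{AW} treated the deformed shuffle for $k=1$ and fixed $q>1$. As recorded in \cite{BCGS}, the case of general $k$ has not been studied, even for $q=1$.

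This paper settles both questions for the symmetric group. Theorem~\ref{thm:product} replaces the recursion by a single product, which bounds every eigenvalue and is exact for almost all of those that matter. Theorem~\ref{thm:main} passes from the eigenvalues to the operators themselves: it gives the limit law of a random entry of any product $\nu_{k_1}\cdots\nu_{k_t}$, with no condition on the growth of $t$ or of the $k_i$. Cutoff and the limit profile follow for every $k=k(n)$ (Corollary~\ref{corl:cutoff}). The profile is not Poissonian, as it is for random transpositions and many other conjugacy class walks \cite{Tey,Tey2}. It is given by the solution of the Kardar--Parisi--Zhang (KPZ) equation at a finite time, whose law was computed by Gideon Amir, Ivan Corwin and Jeremy Quastel \cite{ACQ}.

The case of one shuffle answers an older question. Ross Pinsky proved that the number of increasing subsequences of length $m$ in a random permutation obeys a law of large numbers if $m=o(n^{2/5})$ \cite{P1}, and that it does not if $m/n^{4/9}\to\infty$ \cite{P2}. Corollary~\ref{corl:pinsky} closes this gap and gives the law at the threshold.

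Section~\ref{sec:op} sets up the operators, and Section~\ref{sec:results} states the results after the background they need. The theorems are proved in Section~\ref{sec:proofs}.

\section{The operators and their products}\label{sec:op}

A deck is a word of length $n$, and $\sigma\in S_n$ acts on it by moving the letter in position $x$ to position $\sigma(x)$. Let $\noninv_m(\sigma)$ count the increasing subsequences of length $m$ in $\sigma$, and write $(n)_k=n(n-1)\cdots(n-k+1)$. The operator $\nu_k$ and the associated transition operator are
\[
\nu_k=\sum_{\sigma\in S_n}\noninv_{n-k}(\sigma)\,\sigma,\qquad P_k=\frac{\nu_k}{k!\binom nk^2}.
\]
They are self-adjoint, because $\noninv_m(\sigma)=\noninv_m(\sigma^{-1})$.

As in \cite{DS}, we use three linear operators on words. The operator $\sh_a$ sums over all ways of inserting the letter $a$, the operator $\partial_a$ over all ways of deleting one $a$, and $\theta_{a,b}$ over all ways of replacing one $a$ by $b$. When words are declared orthonormal, $\sh_a$ and $\partial_a$ are adjoint. On words of length $n$,
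\begin{equation}\label{eq:Pk}
P_k=\frac1{(n)_k^2}\sum_{a_1,\ldots,a_k}\sh_{a_1}\cdots\sh_{a_k}\,\partial_{a_k}\cdots\partial_{a_1}.
\end{equation}
Insertions commute with each other, and so do deletions. On words of length $l$,
\begin{equation}\label{eq:comm}
[\partial_a,\sh_b]=\theta_{a,b}+\delta_{ab}(l+1),\qquad
[\theta_{a,b},\sh_c]=\delta_{ac}\sh_b,\qquad
[\partial_c,\theta_{a,b}]=\delta_{bc}\partial_a.
\end{equation}
In each relation, the term with a $\delta$ comes from acting on the letter just created. The term $\theta_{a,b}$ appears because deleting a letter merges the two slots next to it.

A \textit{schedule} is a list $\bk=(k_1,\ldots,k_t)$ with $t\ge1$ and $1\le k_i\le n-1$. We write
\[
P=P_{k_1}\cdots P_{k_t}=\frac1{n!}\sum_{\sigma\in S_n}L(\sigma)\,\sigma .
\]
Functions on $S_n$ are regarded as random variables under the uniform measure. Thus $L$ is a random entry of the matrix of $P$, scaled to have mean $1$. The total variation distance to uniformity after these shuffles is
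\[
\dist(\bk)=\tfrac12\E|L-1|=\E(1-L)^+.
\]
To a schedule we attach four numbers:
\[
\rho=\prod_{i=1}^t\frac{n-k_i}{n},\qquad
s=\sum_{i=1}^t\Big(\frac1{n-k_i}-\frac1n\Big),\qquad
h=n\sqrt{2s},\qquad
\tau=\frac{n^2\rho^4}{2s}.
\]
Here $\rho$ is the probability that a given card is never picked, and $h$ will be the scale on which such a card is displaced by the others. The limit depends only on $\tau$.

\begin{ex}\label{ex:tau}
If all $k_i$ equal $k$, and $\kappa=\log\frac n{n-k}$, then
\[
\tau=\frac{n^3e^{-4\kappa t}}{2t(e^\kappa-1)}.
\]
For a single shuffle with $k=n-m$, we have $L=\noninv_m/\E\noninv_m$ and $\tau=\frac{m^5}{2n(n-m)}$.
\end{ex}

\begin{rmq}
The relations \eqref{eq:comm} also give a non-recursive reason why the $\nu_k$ commute, which Reiner asked for (see the introduction of \cite{BCGS}). Take an alphabet of $N\ge n$ letters and one more index $*$. The relations say that
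\[
E_{ba}=\theta_{a,b},\qquad E_{b*}=\sh_b,\qquad E_{*a}=-\partial_a,\qquad E_{**}=-(l+1)
\]
define an action of $\mathfrak{gl}_{N+1}$ on the span of all words. (An action of $U(N,1)$ on the full Fock space goes back to Dan Voiculescu \cite{Voi}.) By \eqref{eq:Pk}, each $\nu_k$ comes from the centralizer of $\mathfrak{gl}_N$ in the enveloping algebra of $\mathfrak{gl}_{N+1}$. This centralizer is commutative, since the finite-dimensional simple modules separate the elements of the enveloping algebra and are multiplicity-free over $\mathfrak{gl}_N$.
\end{rmq}

\section{Eigenvalues and mixing}\label{sec:results}

\subsection{Horizontal strips and the known recursion}

We follow \cite{Sagan} for the representation theory of $S_n$. For $\lambda\vdash n$, the Specht module $S^\lambda$ has dimension $f^\lambda$. The \textit{level} of $\lambda$ is $r=n-\lambda_1$, and $\bar\lambda=(\lambda_2,\lambda_3,\ldots)\vdash r$. Choosing the entries below the first row, and using the hook length formula, one gets the standard estimates
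\begin{equation}\label{eq:dim}
f^\lambda\le\binom nrf^{\bar\lambda},\qquad f^\lambda=\big(1-O_r(1/n)\big)\binom nrf^{\bar\lambda}.
\end{equation}

The \textit{diagonal index} of a cell is its column number minus its row number. A skew shape $\lambda/\mu$ is a \textit{horizontal strip} if $\lambda_1\ge\mu_1\ge\lambda_2\ge\mu_2\ge\cdots$. The diagonal indices of a horizontal strip increase strictly from left to right. In this case $\mu/\bar\lambda$ is also a horizontal strip, so $|\mu|\ge r$.

An \textit{ascent} of a standard tableau is its largest entry, or an entry $i$ such that $i+1$ is not in a lower row. Let $d^\mu$ count the \textit{desarrangement tableaux} of shape $\mu$, those whose first ascent is even, with $d^\emptyset=1$. The following is the main theorem of \cite{Laf}, in the form given in \cite[Theorem 3 and Section 5]{BCGS}. It is the only result on shuffles that we quote.

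\begin{thm}[\cite{DS,Laf,BCGS}]\label{thm:known}
For $\lambda\vdash n$, the module $S^\lambda$ has a basis of common eigenvectors of the $\nu_k$ in which each horizontal strip $\lambda/\mu$ labels $d^\mu$ vectors. Their eigenvalues satisfy $v_0(\lambda/\mu)=1$ and $v_k(\lambda/\mu)=0$ for $k>n-|\mu|$. For the other values of $k$,
\[
v_k(\lambda/\mu)=v_k(\lambda^-/\mu)+(n+1-k+c)\,v_{k-1}(\lambda^-/\mu),
\]
where $\lambda^-$ is $\lambda$ without the rightmost cell of the strip, and $c$ is the diagonal index of that cell.
\end{thm}

\subsection{A product formula}

\begin{thm}\label{thm:product}
Let $0\le r\le j\le n$, and consider the horizontal strips $\lambda/\mu$ such that $\lambda\vdash n$ has level $r$ and $|\mu|=j$.
\begin{enumerate}
\item[(a)] For every $k$,
\[
0\le v_k(\lambda/\mu)\le\binom{n-j}{k}(n+j-r)_k,
\]
and the upper bound is attained if the strip lies in the first row.
\item[(b)] If $r\ge1$, the total multiplicity $\sum f^\lambda d^\mu$ of these strips in $\CSn$ is at most $(n)_r\binom{j-1}{r-1}$.
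\item[(c)] If $r\ge1$, there is a subspace of $\CSn$ of dimension at least $\big(1-O_r(1/j)\big)(n)_r\binom{j-1}{r-1}$ on which every $\nu_k$ acts as the scalar $\binom{n-j}k(n+j-r)_k$.
\end{enumerate}
\end{thm}

Mixing turns out to be governed by bounded $r$ and large $j$. By (c), almost nothing is lost in (a) and (b) in that range.

\begin{ex}
For $n=4$ and $k=2$, the strips $(4)/\emptyset$, $(3,1)/(1,1)$ and $(2,1,1)/(1,1)$ have eigenvalues $72$, $20$ and $4$. The products in (a) are $72$, $20$ and $12$. In general the product is non-increasing in $r$ and in $j$, and $d^{(1)}=0$. So the second largest eigenvalue occurs at $(r,j)=(1,2)$ and equals $\binom{n-2}k(n+1)_k$, in agreement with \cite{BCGS}.
\end{ex}

\subsection{The continuum directed polymer}

Let $I_r$ be the $r$-fold Wiener--Itô integral with respect to white noise on $(0,1)\times\R$. We use the following facts \cite{Janson}. The variables $I_1(\phi)$ are jointly Gaussian and centered, with variance $\|\phi\|_2^2$. If the $\phi_i$ have disjoint supports, then $I_r(\phi_1\otimes\cdots\otimes\phi_r)=\prod_iI_1(\phi_i)$. Integrals of different orders are orthogonal, and $\E I_r(g)^2\le r!\,\|g\|_2^2$, with equality for symmetric $g$.

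For distinct $u_1,\ldots,u_r\in(0,1)$, let $z\mapsto p_r(u,z)$ be the joint density of a standard Brownian bridge at these times. It is the centered Gaussian density with covariance $\min(u_i,u_j)-u_iu_j$. The \textit{partition function of the continuum directed polymer} is
\[
Z_\tau=1+\sum_{r\ge1}\frac{\tau^{r/4}}{r!}\,I_r(p_r),\qquad 0\le\tau<\infty.
\]
If the $u_i$ cut $(0,1)$ into intervals of lengths $g_0,\ldots,g_r$, then $\int p_r^2\,dz=(4\pi)^{-r/2}(g_0\cdots g_r)^{-1/2}$. Dirichlet's integral and the duplication formula give
\begin{equation}\label{eq:normp}
\|p_r\|_2^2=\frac{r!\,\sqrt\pi}{2^r\,\Gamma(\frac{r+1}2)}=\Gamma\Big(\frac r2+1\Big).
\end{equation}
Hence $Z_\tau$ depends continuously on $\tau$ in $L^2$, has mean $1$, and has variance
\[
V(\tau)=\sum_{r\ge1}\frac{\Gamma(\frac r2+1)}{r!}\,\tau^{r/2}=\sqrt\tau\int_0^\infty e^{\sqrt\tau x-x^2}\,dx.
\]

By Brownian scaling, $Z_\tau$ has the law of the positive variable $e^{\mathcal F(\tau,0)}$ of \cite{ACQ}. This is the solution at time $\tau$ of the stochastic heat equation with delta initial condition, divided by the heat kernel. The distribution function $F_\tau$ of $\log Z_\tau+\tau/24$ is the \textit{KPZ crossover distribution}, for which \cite[Theorem 1.1]{ACQ} gives a formula in terms of Fredholm determinants. We need only one fact from that paper: as $\tau\to\infty$, the variable $\tau^{-1/3}(\log Z_\tau+\tau/24)$ converges in law, to a multiple of a Tracy--Widom variable. In particular $Z_\tau\to0$ in probability. We set $Z_\infty=0$ and
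\[
\Psi(\tau)=\E(1-Z_\tau)^+ .
\]
Then $\Psi$ is continuous on $[0,\infty]$, with $\Psi(0)=0$ and $\Psi(\infty)=1$. For $0<\tau<\infty$,
\[
\Psi(\tau)=\tfrac12\E|Z_\tau-1|=\int_{-\infty}^0e^y\,F_\tau\Big(y+\frac\tau{24}\Big)\,dy\ \in(0,1).
\]

\subsection{Main result: The limit of a product of shuffles}

\begin{thm}\label{thm:main}
For each $n$, choose any schedule $\bk$, and suppose that $\tau\to\tau_0\in[0,\infty]$ as $n\to\infty$. Then $L$ converges in law to $Z_{\tau_0}$. If $\tau_0<\infty$, then also $\E(L-1)^2\to V(\tau_0)$. Moreover,
\[
\lim_{n\to\infty}\ \sup_{\bk}\ \big|\dist(\bk)-\Psi(\tau(\bk))\big|=0,
\]
where the supremum is over all schedules for $n$ cards.
\end{thm}

\begin{corl}\label{corl:cutoff}
Let $1\le k=k(n)\le n-1$ and $\kappa=\log\frac n{n-k}$. Let $\dist(t)$ be the distance to uniformity after $t$ applications of $P_k$, and let $t_*>0$ solve $2t_*(e^\kappa-1)e^{4\kappa t_*}=n^3$. Then $\kappa t_*\to\infty$ and
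\[
\sup_{t\ge1}\big|\dist(t)-\Psi\big(e^{-4\kappa(t-t_*)}\big)\big|\longrightarrow0 .
\]
So there is cutoff at $t_*$, with window $1/\kappa$. In particular:
\begin{enumerate}
\item[(a)] If $k=o(n)$ and $\kappa t=\frac34\log n-\frac14\log\log n+c+o(1)$, then $\dist(t)\to\Psi(\frac23e^{-4c})$. For the random-to-random shuffle, this reads
\[
\dist\Big(\Big\lfloor\tfrac34n\log n-\tfrac14n\log\log n+cn\Big\rfloor\Big)\longrightarrow\Psi\Big(\tfrac23e^{-4c}\Big).
\]
\item[(b)] If $t$ is fixed and $(n-k)/n^{(4t-2)/(4t+1)}\to c\in[0,\infty]$, then $\dist(t)\to\Psi\big(c^{4t+1}/(2t)\big)$. Thus $t$ shuffles mix the deck if and only if $n-k=o(n^{(4t-2)/(4t+1)})$.
\end{enumerate}
\end{corl}

\begin{proof}
Put $y=\kappa t_*$. Then $2ye^{4y}=n^3\kappa/(e^\kappa-1)\ge n^3e^{-\kappa}\ge n^2$, so $y\to\infty$. By Example~\ref{ex:tau}, at $t=t_*+c/\kappa$ we have $\tau=e^{-4c}/(1+c/y)$. This is decreasing in $c$ and tends to $e^{-4c}$ locally uniformly. Since $\Psi$ is continuous on $[0,\infty]$, the first claim follows from Theorem~\ref{thm:main}. For (a) and (b), substitute in the formula of Example~\ref{ex:tau}.
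\end{proof}

Applying Theorem~\ref{thm:main} to the single shuffle of Example~\ref{ex:tau} gives the next statement.

\begin{corl}\label{corl:pinsky}
Let $1\le m<n$ and $m/n^{2/5}\to c\in[0,\infty]$. For a uniform random permutation, $\noninv_m/\E\noninv_m$ converges in law to $Z_{c^5/2}$. In particular, it tends to $1$ in probability if and only if $c=0$, and it tends to $0$ if $c=\infty$.
\end{corl}

\subsection{Decks with repeated cards}

Suppose that the deck has $N$ different letters, with multiplicities $\alpha_1\ge\cdots\ge\alpha_N$. Let $\dist_\alpha(\bk)$ be the distance between the shuffled word and a uniform word with these multiplicities, for the worst initial word.

\begin{thm}\label{thm:repeat}
Suppose that $\tau\to\tau_0\in(0,\infty)$. If $\alpha_1=o(h)$, then $\dist_\alpha(\bk)\to\Psi(\tau_0)$. If $N=o(n/h)$, then $\dist_\alpha(\bk)\to0$.
\end{thm}

\begin{ex}
For $k=1$, inside the window, $h\sim(\frac32n\log n)^{1/2}$. Suppose that all letters have the same multiplicity. The profile is unchanged if this multiplicity is $o(\sqrt{n\log n})$, and the deck is already mixed if it is of larger order than $\sqrt{n\log n}$.
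\end{ex}

\section{How it works: From horizontal strips to Brownian bridges}\label{sec:proofs}

Informally, the cards that are never picked end up along a Brownian bridge of amplitude $h$ around the diagonal of the permutation matrix, and the other cards form a noise that hides them. These same cards drive Subag's lower bound \cite{Subag}. To get a proof, we split $L$ by levels, as Diaconis and Shahshahani \cite{DiSh} and Teyssier \cite{Tey} did for random transpositions. Level $r$ will converge to the $r$-th term of $Z_\tau$. Passing to the limit term by term in such a series is the method of Alberts, Khanin and Quastel \cite{AKQ} for lattice polymers.

We write $\|A\|$ for the Hilbert--Schmidt norm of a matrix, and $\|\cdot\|_2$ for $L^2$ norms.

\subsection{Bounding the eigenvalues}

\begin{proof}[Proof of Theorem~\ref{thm:product}(a)]
Fix $\mu\vdash j$ and $r\le j$, and put $w_k(n)=\binom{n-j}k(n+j-r)_k$. Apply the identity $pq=(p-k)(q-k)+k(p+q-k)$ to $p=n-j$ and $q=n+j-r$. For $1\le k\le n-j$, it gives
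\[
w_k(n)=w_k(n-1)+(2n-r-k)\,w_{k-1}(n-1).
\]
We show by induction on $n$ that $0\le v_k(\lambda/\mu)\le w_k(n)$ for every horizontal strip $\lambda/\mu$ with $\lambda\vdash n$ whose diagonal indices are at most $n-r-1$. This covers the partitions of level $r$.

The two sides agree when $k=0$ or $k>n-j$. Otherwise we use the recursion of Theorem~\ref{thm:known}. The diagonal indices of $\lambda^-/\mu$ are at most $n-r-2$, so the induction hypothesis applies to it. The strip lies in the first $j+1$ rows, so $-j\le c\le n-r-1$. Hence
\[
1\le n+1-k+c\le2n-r-k,
\]
and the bound follows. If the strip lies in the first row and $\lambda$ has level $r$, then $c=n-r-1$ at every step, and equality holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}(b)]
Since $d^{(1)}=0$, we may assume $j\ge2$. In a desarrangement tableau, $2$ lies below $1$. By the branching rule, $d^\mu$ is therefore at most the dimension of the $(-1)$-eigenspace of the transposition $(1\,2)$ on $S^\mu$.

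Fix $\lambda$. Each $\mu/\bar\lambda$ is a horizontal strip, so by Pieri's rule the direct sum of the $S^\mu$ embeds in the module induced from $S^{\bar\lambda}\otimes S^{(j-r)}$ to $S_j$. This module is a direct sum of spaces of dimension $f^{\bar\lambda}$, indexed by the $r$-subsets of $\{1,\ldots,j\}$. The transposition acts trivially on those whose subset avoids $1$ and $2$. It exchanges in pairs those whose subset contains exactly one of them. Thus
\[
\sum_\mu d^\mu\le\Big[\binom{j-2}{r-1}+\binom{j-2}{r-2}\Big]f^{\bar\lambda}=\binom{j-1}{r-1}f^{\bar\lambda}.
\]
As $\sum_\lambda(f^{\bar\lambda})^2\le r!$, we obtain
\begin{equation}\label{eq:mult}
\sum_{\lambda,\mu}f^{\bar\lambda}d^\mu\le r!\binom{j-1}{r-1}.
\end{equation}
Together with \eqref{eq:dim}, this proves (b).
\end{proof}

For $P_k$, the product in (a) becomes
\[
b_k(r,j)=\prod_{l=n-k+1}^n\frac{(l-j)(l+j-r)}{l^2}.
\]
Given a schedule, let $b(r,j)=\prod_ib_{k_i}(r,j)$. Let $\cL$ be the multiset union of the intervals $\{n-k_i+1,\ldots,n\}$, so that
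\[
\rho=\prod_{l\in\cL}\Big(1-\frac1l\Big),\qquad s=\sum_{l\in\cL}\frac1{l(l-1)}.
\]
Let $1\le r\le j\le n$. If $j\ge\min\cL$, then $b(r,j)=0$. Otherwise
\begin{equation}\label{eq:bprod}
b(r,j)=\prod_{l\in\cL}\Big(1-\frac rl\Big)\Big(1-\frac{j(j-r)}{l(l-r)}\Big),
\end{equation}
with all factors positive. In both cases,
\begin{equation}\label{eq:bbound}
0\le b(r,j)\le\rho^re^{-sj(j-r)}.
\end{equation}

\subsection{The second moment}

Fourier inversion gives an orthogonal decomposition $L=1+\sum_{r\ge1}L_r$, where
\begin{equation}\label{eq:fourier}
L_r(\sigma)=\sum_{\lambda_1=n-r}f^\lambda\tr_{S^\lambda}(\sigma^{-1}P),\qquad
\|L_r\|_2^2=\sum_{\lambda_1=n-r}f^\lambda\tr_{S^\lambda}(P^2).
\end{equation}

\begin{prop}\label{prop:l2}
For every $n$ and every schedule with $\varepsilon=n\rho^2<1$,
\[
\E(L-1)^2\le\frac1{1-\varepsilon}\Big(\varepsilon+V\Big(\frac\tau{(1-\varepsilon)^2}\Big)\Big).
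\]
\end{prop}

\begin{proof}
Use parts (a) and (b) of Theorem~\ref{thm:product} and \eqref{eq:bbound}, and write $j=i+r$:
\[
\E(L-1)^2\le\sum_{i\ge0}\sum_{r\ge1}\varepsilon^r\binom{i+r-1}{r-1}e^{-2si^2}
=\frac1{1-\varepsilon}\sum_{i\ge0}\frac{\varepsilon\,e^{-2si^2}}{(1-\varepsilon)^i}.
\]
Let $\gamma=-\log(1-\varepsilon)$. Since $\varepsilon(1-\varepsilon)^{-i}=\int_{i-1}^i\gamma e^{\gamma x}dx$, the terms with $i\ge1$ in the last sum add up to at most $\int_0^\infty\gamma e^{\gamma x-2sx^2}dx=V(\gamma^2/(2s))$. Finally, $\gamma\le\varepsilon/(1-\varepsilon)$ and $\varepsilon^2/(2s)=\tau$.
\end{proof}

We call a sequence of schedules \textit{critical} if $\tau\to\tau_0\in(0,\infty)$.

\begin{lem}\label{lem:scales}
If $\tau$ stays bounded, then $n\rho^2\to0$ and $ns\to\infty$. For a critical sequence, we also have $s\to0$, $h\to\infty$, $h/n\to0$ and $\max_{l\in\cL}1/l=O(s)$.
\end{lem}

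\begin{proof}
With $y_i=k_i/(n-k_i)$, we have $ns=\sum y_i$ and $1/\rho=\prod(1+y_i)$. Hence
\[
\log(1/\rho)\le ns\le1/\rho.
\]
The right inequality gives $\tau\ge n^3\rho^5/2$, so $\rho=O(n^{-3/5})$ and $n\rho^2\to0$. The left one then gives $ns\to\infty$. For a critical sequence, $(h/n)^2=2s=(n\rho^2)^2/\tau\to0$, while $h^2=2n\cdot ns\to\infty$. Lastly, $1/(n-k_i)\le s+1/n=O(s)$.
\end{proof}

\subsection{Following $r$ marked cards}

Let $M_{l,r}$ be the span of the words of length $l$ made of the \textit{marked} letters $1,\ldots,r$, once each, and of $l-r$ \textit{blanks} $0$. Such a word is determined by the tuple $x=(x_1,\ldots,x_r)$ of positions of the marked letters. Write $U=\sh_0$, $D=\partial_0$ and $\theta_i=\theta_{i,0}$. The map $\theta_i$ forgets $x_i$.

Let $r\ge1$. By Young's rule, $M_{n,r}$ contains only Specht modules of level at most $r$, it contains all of them, and those of level $r$ have multiplicity $f^{\bar\lambda}$. Let $H\subseteq M_{n,r}$ be the sum of the isotypic components of level $r$, and let $\Pi$ be the orthogonal projection onto $H$.

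\begin{lem}\label{lem:top}
A vector of $M_{n,r}$ killed by $\theta_1,\ldots,\theta_r$ lies in $H$.
\end{lem}

\begin{proof}
Every Specht module of level less than $r$ occurs in $M_{n,r-1}$. So it is enough to show that every $S_n$-equivariant map $M_{n,r}\to M_{n,r-1}$ kills the vector. The orbit of a pair of tuples $(x,y)$ is determined by the set of coincidences $x_i=y_{i'}$. By inclusion--exclusion, the equivariant maps are spanned by the matrices $\prod\mathbf 1[x_i=y_{i'}]$, where the product runs over the pairs of a partial matching between $\{1,\ldots,r\}$ and $\{1,\ldots,r-1\}$. Such a matrix does not involve some $x_i$, and so it factors through $\theta_i$.
\end{proof}

On $M_{n,r}$, the part of \eqref{eq:Pk} in which no marked card is picked is
\[
K_k=\frac{U^kD^k}{(n)_k^2}.
\]
It is self-adjoint. Let $N_{j,r}$ be the kernel of $D$ on $M_{j,r}$. Let $N'_{j,r}$ be the subspace of $N_{j,r}$ killed by $\partial_i$ and $\theta_i$ for all $1\le i\le r$.

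\begin{prop}\label{prop:marked}
Let $1\le r\le n$.
\begin{enumerate}
\item[(a)] The map $U$ is injective, $M_{n,r}=\bigoplus_{j=r}^nU^{n-j}N_{j,r}$, and $\dim N_{j,r}=r!\binom{j-1}{r-1}$. On $U^{n-j}N_{j,r}$, the operator $K_k$ acts as the scalar $b_k(r,j)$.
\item[(b)] The space $U^{n-j}N'_{j,r}$ lies in $H$, and $P_k=K_k$ on it.
\item[(c)] We have $\dim N'_{j,r}=\big(1-O_r(1/j)\big)\dim N_{j,r}$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By \eqref{eq:comm}, $DU=UD+(2l+1-r)$ on $M_{l,r}$. Since $D=U^*$, this operator is positive definite. So $U$ is injective, and $M_{l,r}=N_{l,r}\oplus UM_{l-1,r}$. This gives the decomposition, and $\dim N_{j,r}=(j)_r-(j-1)_r$. For $v\in N_{j,r}$ and $l>j$, the same relation yields
\[
DU^{l-j}v=\sum_{i=j}^{l-1}(2i+1-r)\,U^{l-j-1}v=(l-j)(l+j-r)\,U^{l-j-1}v.
\]
Iterating this, and using $Dv=0$ if $k>n-j$, we get the eigenvalue $b_k(r,j)$.

(b) For $i\ge1$, we have $\partial_iU=U\partial_i+\theta_i$ and $\theta_iU=U\theta_i$. So $U^{n-j}N'_{j,r}$ is killed by all the $\partial_i$ and $\theta_i$. It lies in $H$ by Lemma~\ref{lem:top}. Since deletions commute, every term of \eqref{eq:Pk} involving a marked letter vanishes on it.

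(c) We have $D\partial_i=\partial_iD$ and $D\theta_i=\theta_iD+\partial_i$. Up to renaming the marked letters, $\partial_i$ therefore maps $N_{j,r}$ to $N_{j-1,r-1}$, and $\theta_i$ maps $N_{j,r}\cap\ker\partial_i$ to $N_{j,r-1}$. The codimension of $N'_{j,r}$ is thus at most $r(\dim N_{j-1,r-1}+\dim N_{j,r-1})$. For $r\ge2$, this is $O_r(j^{r-2})$. For $r=1$ and $j\ge2$ it is zero, because $N_{l,0}=0$ for $l\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}(c)]
Let $e_\lambda$ be the dimension of the subspace of $S^\lambda$ on which every $P_k$ acts as $b_k(r,j)$. Proposition~\ref{prop:marked} gives $\sum f^{\bar\lambda}e_\lambda\ge\dim N'_{j,r}$, where the sum is over the partitions of level $r$. Now use \eqref{eq:dim} to bound $\sum f^\lambda e_\lambda$ from below.
\end{proof}

Put $K=K_{k_1}\cdots K_{k_t}$. The next proposition is the central step. It says that level $r$ sees only the event that none of the $r$ marked cards is ever picked. From now on, implied constants may depend on $r$.

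\begin{prop}\label{prop:compare}
For a critical sequence and fixed $r\ge1$,
\[
\|K\|^2\sim\Gamma\Big(\frac r2+1\Big)\rho^{2r}(2s)^{-r/2}\qquad\text{and}\qquad\|P\Pi-K\|=o(\|K\|).
\]
\end{prop}

\begin{proof}
By Proposition~\ref{prop:marked}(a),
\begin{equation}\label{eq:normK}
\|K\|^2=\sum_{j=r}^nr!\binom{j-1}{r-1}b(r,j)^2.
\end{equation}
Fix $C$, and let $r\le j\le Cs^{-1/2}$. By Lemma~\ref{lem:scales}, $j<\min\cL$ for large $n$, and uniformly in $l\in\cL$,
\[
\frac{j(j-r)}{l(l-r)}=\frac{j(j-r)}{l(l-1)}\big(1+O(s)\big)=O(s).
\]
Also $\log(1-r/l)=r\log(1-1/l)+O(l^{-2})$. So \eqref{eq:bprod} gives $b(r,j)=\rho^re^{-sj^2+o(1)}$, uniformly in this range. The larger values of $j$ are controlled by \eqref{eq:bbound}. With $x=j\sqrt{2s}$, dominated convergence gives
\[
(2s)^{r/2}\rho^{-2r}\|K\|^2\longrightarrow r\int_0^\infty x^{r-1}e^{-x^2}dx=\Gamma\Big(\frac r2+1\Big).
\]

Let $\Pi'$ be the orthogonal projection onto $\bigoplus_jU^{n-j}N'_{j,r}$. Then $\|K-K\Pi'\|^2=\|K\|^2-\|K\Pi'\|^2$ is obtained from \eqref{eq:normK} by multiplying the $j$-th term by a factor $O(1/j)$. Each fixed term is $O(\rho^{2r})=o(\|K\|^2)$. Hence $\|K-K\Pi'\|=o(\|K\|)$.

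Theorem~\ref{thm:product}(a), \eqref{eq:mult} and \eqref{eq:normK} show that $\|P\Pi\|^2\le\|K\|^2$. By Proposition~\ref{prop:marked}(b), the range of $\Pi'$ lies in $H$, and $P\Pi'=K\Pi'$. Therefore
\[
\|P\Pi-K\Pi'\|^2=\|P\Pi\|^2-\|P\Pi'\|^2\le\|K\|^2-\|K\Pi'\|^2=o(\|K\|^2).
\]
The triangle inequality finishes the proof.
\end{proof}

\subsection{The unpicked cards follow a Brownian bridge}

For an operator $A$ on $M_{n,r}$, let $A(x,y)$ be the coefficient of the word $y$ in the image of the word $x$. Define a step function on $(0,1)^r\times\R^r$ by
\[
\widetilde A(u,z)=A(x,y),\qquad x_i=\lceil nu_i\rceil,\quad y_i=x_i+\lceil hz_i\rceil,
\]
with value $0$ unless $x$ and $y$ are tuples of distinct positions. Then
\begin{equation}\label{eq:tilde}
\|\widetilde A\|_2^2=(nh)^{-r}\|A\|^2.
\end{equation}

\begin{prop}\label{prop:bridge}
Let $B_r=(h/\rho)^rK$, acting on $M_{n,r}$. For a critical sequence, $\widetilde B_r\to p_r$ in $L^2$.
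\end{prop}

\begin{proof}
By \eqref{eq:normp}, \eqref{eq:tilde} and Proposition~\ref{prop:compare}, we have $\|\widetilde B_r\|_2\to\|p_r\|_2$. So it suffices to prove weak convergence, tested against continuous functions with compact support.

For each $x$, the sum $\sum_yK(x,y)=b(r,r)$ is at most $\rho^r$ and asymptotic to $\rho^r$. After division by $b(r,r)$, the operator $K$ is the transition matrix of a succession of elementary moves, two for each $l\in\cL$. One deletes a uniform blank from a word of length $l$. The other inserts a blank in a uniform slot of a word of length $l-1$. Fix distinct $u_1,\ldots,u_r$, start from $x_i=\lceil nu_i\rceil$, and let $Y$ be the final tuple of positions. By dominated convergence in $u$, it is enough to show that $(Y-x)/h$ converges in law to the density $p_r(u,\cdot)$.

Let $X_i$ be the position of the letter $i$ divided by the current length. In a given move, let $\chi_i$ be the indicator that the blank deleted or inserted lies before the letter $i$. The increment of $X_i$ is
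\[
\frac{X_i-\chi_i}{l-1}\ \text{ for a deletion},\qquad\frac{\chi_i-X_i}l\ \text{ for an insertion}.
\]
Given the past, the events $\{\chi_i=1\}$ are nested and have probabilities $X_i+O(1/l)$. The increments are thus $O(1/l)$, their conditional means are $O(l^{-2})$, and their conditional covariances are
\[
\frac{\min(X_i,X_j)-X_iX_j+O(1/l)}{l(l-1)}.
\]
The weights $1/(l(l-1))$ of all the moves add up to $2s$. So the total drift is $O(s)=o(\sqrt s)$, and the martingale part has variance $O(s)$. By Doob's inequality, the maximum of $|X_i-u_i|$ over all the moves tends to $0$ in probability. Consequently, the sum of the conditional covariances, divided by $2s$, tends in probability to $\min(u_i,u_j)-u_iu_j$. By Lemma~\ref{lem:scales}, all increments are $O(s)=o(\sqrt s)$. The martingale central limit theorem \cite[Chapter 3]{HH} now applies to the total increment of $X$ divided by $\sqrt{2s}$, which is $(Y-x)/h$.
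\end{proof}

\subsection{A uniform permutation looks like white noise}\label{sec:noise}

We keep a critical sequence. For an operator $A$ on $M_{n,r}$, define a function on $S_n$ by
\[
J_r(A)(\sigma)=h^{-r/2}\tr(\sigma^{-1}\Pi A).
\]
Since $\Pi$ commutes with $\sigma$, we have $J_r(A)=J_r(A\Pi)$. For an operator $A'$ on $S^\lambda$, Schur orthogonality gives $\E|\tr(\sigma^{-1}A')|^2=\|A'\|^2/f^\lambda$. The space $H$ is an orthogonal sum of at most $r!$ simple modules, whose dimensions are of order $n^r$. With \eqref{eq:tilde}, this gives a constant $C_r$ such that
\begin{equation}\label{eq:Jbound}
\|J_r(A)\|_2\le C_r\|\widetilde A\|_2 .
\end{equation}

\begin{lem}\label{lem:level}
For fixed $r\ge1$,
\[
\|L_r\|_2^2\longrightarrow\frac{\Gamma(\frac r2+1)}{r!}\,\tau_0^{r/2}\qquad\text{and}\qquad
\Big\|L_r-\frac{\tau_0^{r/4}}{r!}J_r(B_r)\Big\|_2\longrightarrow0 .
\]
\end{lem}

\begin{proof}
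By \eqref{eq:dim} and \eqref{eq:fourier}, $\|L_r\|_2^2\sim\binom nr\|P\Pi\|^2$. Proposition~\ref{prop:compare} then gives the first limit. The terms of $L_r$ in \eqref{eq:fourier} are orthogonal, so replacing $f^\lambda$ by $\binom nrf^{\bar\lambda}$ changes $L_r$ by $o(1)$ in $L^2$. The result of this replacement is
\[
\binom nr\tr(\sigma^{-1}\Pi P)=\binom nr\rho^rh^{-r/2}\,J_r\big((h/\rho)^rP\Pi\big).
\]
The prefactor tends to $\tau_0^{r/4}/r!$, because $n\rho/\sqrt h=\tau^{1/4}$. By Proposition~\ref{prop:compare} and \eqref{eq:Jbound}, the function $J_r(B_r)$ is bounded in $L^2$ and differs from $J_r((h/\rho)^rP\Pi)$ by $o(1)$.
\end{proof}

It remains to compare $J_r$ with $I_r$. A \textit{test function} is a real continuous function $\phi$, given together with an open interval $O\subseteq(0,1)$ such that $\phi$ has compact support in $O\times\R$. Let $E=\{x:x/n\in O\}$, and consider the $n\times n$ matrix
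\[
a^0_\phi(x,y)=\phi\Big(\frac xn,\frac{y-x}h\Big).
\]
For large $n$ it is supported on $E\times E$, since $h=o(n)$. On this block, subtract the row and column means and add back the overall mean. This gives a matrix $a_\phi$, supported on $E\times E$, whose rows and columns sum to zero. The row and column sums of $a^0_\phi$ are $O(h)$, so each entry has changed by $O(h/n)$. Thus $a_\phi$ has bounded entries, and
\begin{equation}\label{eq:center}
\|a_\phi-a_\phi^0\|^2=O(h^2)=o(nh),\qquad\widetilde a_\phi\to\phi\ \text{ in }L^2.
\end{equation}
Put
\[
\xi_\phi(\sigma)=h^{-1/2}\sum_{x=1}^na_\phi(x,\sigma(x)).
\]

\begin{lem}\label{lem:noise}
\begin{enumerate}
\item[(a)] For finitely many test functions, the $\xi_\phi$ converge jointly in law to the $I_1(\phi)$.
\item[(b)] Let $\phi_1,\ldots,\phi_r$ be test functions with disjoint intervals, and let $A(x,y)=\prod_ia_{\phi_i}(x_i,y_i)$. Then $\widetilde A\to\phi_1\otimes\cdots\otimes\phi_r$ in $L^2$, and $J_r(A)=\xi_{\phi_1}\cdots\xi_{\phi_r}$.
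\end{enumerate}
\end{lem}

\begin{proof}
(a) We use Hoeffding's theorem \cite{Hoe}. If the rows and columns of a real matrix $a$ sum to zero, then $\sum_xa(x,\sigma(x))$ has mean $0$ and variance $\|a\|^2/(n-1)$; it is asymptotically normal if $\max a(x,y)^2=o(\|a\|^2/n)$. For a linear combination $a=\sum c_\phi a_\phi$, the entries are bounded and $\|a\|^2/(nh)\to\|\sum c_\phi\phi\|_2^2$. If this limit is positive, the theorem applies, because $h\to\infty$. If it is zero, then $\sum c_\phi\xi_\phi\to0$ in $L^2$. The Cramér--Wold device gives (a).

(b) The sets $E$ are disjoint, so the product vanishes unless the $x_i$ are distinct and the $y_i$ are distinct. The convergence therefore follows from \eqref{eq:center}. Summing $A(x,y)$ over any one $y_i$ gives zero, that is, $\theta_iA=0$. By Lemma~\ref{lem:top}, $\Pi A=A$. Hence $J_r(A)=h^{-r/2}\sum_xA(x,\sigma(x))$, and this sum factors.
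\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\tau_0<\infty$, then Proposition~\ref{prop:l2} and Lemma~\ref{lem:scales} give
\begin{equation}\label{eq:limsup}
\limsup\E(L-1)^2\le V(\tau_0).
\end{equation}
This settles the case $\tau_0=0$.

Suppose that $0<\tau_0<\infty$. The limits of the $\|L_r\|_2^2$ in Lemma~\ref{lem:level} add up to $V(\tau_0)$. With \eqref{eq:limsup}, this shows that $\E(L-1)^2\to V(\tau_0)$, and that
\[
\lim_{R\to\infty}\ \limsup_{n\to\infty}\ \sum_{r>R}\|L_r\|_2^2=0.
\]
Let $\eta>0$. Choose $R$ so that discarding the terms with $r>R$ changes both $L$ (for large $n$) and $Z_{\tau_0}$ by at most $\eta/2$ in $L^2$.

The products $\phi_1\otimes\cdots\otimes\phi_r$ of test functions with disjoint intervals span a dense subspace of $L^2$, because the diagonals $u_i=u_j$ have measure zero. For $r\le R$, pick a finite linear combination $g_r$ of such products that is close to $p_r$. Let $A_r$ be the same combination of the operators of Lemma~\ref{lem:noise}(b). By Proposition~\ref{prop:bridge} and \eqref{eq:Jbound},
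\[
\limsup\|J_r(B_r)-J_r(A_r)\|_2\le C_r\|p_r-g_r\|_2 .
\]
Likewise $\|I_r(p_r)-I_r(g_r)\|_2\le\sqrt{r!}\,\|p_r-g_r\|_2$. Now $J_r(A_r)$ is a polynomial in the $\xi_\phi$, and $I_r(g_r)$ is the same polynomial in the $I_1(\phi)$. Take the $g_r$ close enough to the $p_r$, and apply Lemma~\ref{lem:level}. We obtain test functions $\phi_1,\ldots,\phi_m$ and a polynomial $F$, all independent of $n$, such that
\begin{equation}\label{eq:approx}
\limsup\big\|L-F(\xi_{\phi_1},\ldots,\xi_{\phi_m})\big\|_2\le\eta,\qquad
\big\|Z_{\tau_0}-F(I_1(\phi_1),\ldots,I_1(\phi_m))\big\|_2\le\eta.
\end{equation}
Since $\eta$ is arbitrary, Lemma~\ref{lem:noise}(a) shows that $L$ converges in law to $Z_{\tau_0}$. The function $(1-x)^+$ is bounded and continuous on $[0,\infty)$, so $\dist(\bk)\to\Psi(\tau_0)$.

Suppose that $\tau_0=\infty$, and fix $T\in(0,\infty)$. Append entries $1$ to $\bk$ until $\tau$ first becomes at most $T$, and call the new schedule $\bk'$. By Lemma~\ref{lem:scales}, $ns\to\infty$ for $\bk'$. The last entry multiplied $\rho$ by $1-1/n$ and increased $ns$ by $1/(n-1)$, so it multiplied $\tau$ by $1-o(1)$. Hence $\tau(\bk')\to T$. Further shuffles cannot increase the distance to uniformity, and so
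\[
\liminf\dist(\bk)\ge\lim\dist(\bk')=\Psi(T).
\]
Letting $T\to\infty$, we get $\E(1-L)^+\to1$. This means that $L\to0$ in probability.

All of this holds along any subsequence of values of $n$. Every sequence of schedules has a subsequence along which $\tau$ converges in $[0,\infty]$, and $\Psi$ is continuous on this interval. The uniform statement follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:repeat}]
Let $G\subseteq S_n$ be the stabilizer of the initial word. The shuffled word corresponds to the coset $\sigma G$, and its density is the conditional expectation $\bar L=\E(L\mid\sigma G)$. In particular, $\dist_\alpha(\bk)\le\dist(\bk)$.

Suppose that $\alpha_1=o(h)$, and start from a sorted word, so that the orbits of $G$ are intervals of length $o(h)$. For a matrix $a$, let $\bar a$ be obtained by averaging the rows within each orbit. By uniform continuity, the entries of $a^0_\phi-\bar a^0_\phi$ are uniformly $o(1)$, and only $O(nh)$ of them are non-zero. Averaging is a contraction, so \eqref{eq:center} gives $\|a_\phi-\bar a_\phi\|^2=o(nh)$. The statistic $\bar\xi_\phi$ built from $\bar a_\phi$ depends only on $\sigma G$, and $\xi_\phi-\bar\xi_\phi\to0$ in $L^2$ by Hoeffding's variance formula.

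Take $F$ as in \eqref{eq:approx}, and let $W$ be the point of $[0,1/\eta]$ nearest to $F(\bar\xi_{\phi_1},\ldots,\bar\xi_{\phi_m})$. Since $\E(L-1/\eta)^+\le\eta\,\E L^2$, we get
\[
\limsup\E|L-W|\le\eta\,(2+V(\tau_0)).
\]
As $W$ depends only on $\sigma G$, we have $\E|L-\bar L|\le2\,\E|L-W|$. Letting $\eta\to0$ shows that $\E|L-\bar L|\to0$, which proves the first claim.

For the second claim, take any initial word. The function $\bar L$ is the density of $Pe_G$, where $e_G=|G|^{-1}\sum_{g\in G}g$. On a module $S^\lambda$ of level $r$, the operator norm of $P$ is at most $\rho^r$, by \eqref{eq:bbound}. By Young's rule, the rank $m_\lambda$ of the projection $e_G$ on $S^\lambda$ is the number of semistandard tableaux of shape $\lambda$ and content $\alpha$. Such a tableau is determined by its rows after the first. The Robinson--Schensted--Knuth correspondence therefore gives $\sum_{\lambda_1=n-r}f^{\bar\lambda}m_\lambda\le N^r$. With \eqref{eq:dim},
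\[
\E(\bar L-1)^2\le\sum_{r\ge1}\rho^{2r}\sum_{\lambda_1=n-r}f^\lambda m_\lambda\le(1+N\rho^2)^n-1.
\]
This tends to $0$ when $N=o(n/h)$, because $nN\rho^2=\sqrt\tau\,Nh/n$.
\end{proof}

\end{document}
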